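\documentclass[12pt]{article}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[round]{natbib}
\usepackage{enumitem}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\Mc}{\mathcal{M}}

\begin{document}

\title{Pointwise limits and facets of isotonic regression on lattice designs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

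\begin{abstract}
We study the isotonic least squares estimator at a point, for $n$ observations on a $d$-dimensional lattice and a smooth regression function with positive partial derivatives. The estimator attains the local minimax rate $n^{-1/(d+2)}$ for $d=3$, and up to a logarithmic factor for $d=4$. For $d\ge5$, its error multiplied by $n^{2/(3d)}$ converges in probability to a constant, which is determined by an anisotropic total variation problem.

The constant is nonzero where the gradient is diagonal and the level surface is strictly curved to one side. We prove this for the ordinary grid in all sufficiently high dimensions, and for a regular fraction of the grid in every dimension $d\ge5$. Thus the fit that is optimal in sample for all Bregman losses can be pointwise suboptimal by a power of $n$. The cause is that its superlevel sets lock onto the layers of the lattice.
\end{abstract}

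\section{Introduction}\label{sec:intro}

Let $\Lambda$ be a subgroup of finite index in $\Z^d$, and consider observations
\begin{equation}\label{eq:model}
Y_x=f(x/N)+\eps_x,\qquad x\in\Lambda\cap[0,N]^d,
\end{equation}
where $f$ is increasing in each coordinate and the errors are independent and identically distributed. The sample size $n$ is of order $N^d$, and $\Lambda=\Z^d$ gives the ordinary grid. The increasing function that minimizes the sum of squared residuals is
\begin{equation}\label{eq:minmax}
\hat f(x/N)=\max_{U\ni x}\min_{L\ni x}\bar Y(U\cap L)=\min_{L\ni x}\max_{U\ni x}\bar Y(U\cap L).
\end{equation}
Here $U$ and $L$ range over upper and lower sets, and $\bar Y$ denotes an average \citep{RWD}. The same function minimizes every Bregman loss \citep{BBBB}. \citet{JMZ} explain this, for general functionals and partial orders, by showing that each superlevel set of $\hat f$ solves its own optimization problem over upper sets.

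These are statements about the sample. It is natural to ask whether $\hat f$ is also an optimal estimator of $f(p)$ at a point $p$ where $f$ is smooth with positive partial derivatives, and what its limit is. For $d=1$ the rate is the optimal $n^{-1/3}$ and the limit is Chernoff's distribution \citep{Brunk}. For general $d$, \citet{HZ} show that the local minimax rate over increasing functions is $n^{-1/(d+2)}$. It is attained by the block estimator of \citet{FLN}, which uses only rectangles in \eqref{eq:minmax}. They point out that a limit theory for $\hat f$ itself is hard to expect, because there are too many upper sets.

In this paper, we obtain three results on $\hat f$. First, on every lattice,
\[
\hat f(p)-f(p)=\begin{cases}O_P(n^{-1/5}),&d=3,\\ O_P(n^{-1/6}(\log n)^{1/4}),&d=4,\\ O_P(n^{-2/(3d)}),&d\ge5;\end{cases}
\]
see Theorem \ref{thm:rate}. Second, for $d\ge5$, Theorem \ref{thm:limit} gives the limit of the whole error process near $p$. In particular,
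\begin{equation}\label{eq:limit}
N^{2/3}\{\hat f(p)-f(p)\}\to u_q(0)\quad\text{in probability}.
\end{equation}
The function $u_q$ is deterministic. It results from total variation denoising, in the sense of \citet{ROF}, of the quadratic term $q$ in the Taylor expansion of $f$. The total variation is anisotropic, and is given by the superdifferential at $\nabla f(p)$ of a concave function that we call the surface tension.

Third, we show that the surface tension has a corner in the direction $(1,\dots,1)$ for the lattices
\[
\Lambda_m=\{x\in\Z^d: x_1+\dots+x_d\equiv0 \bmod m\},
\]
if $m=1$ and $d$ is large, or if $d\ge5$ and $m$ is large. The limit in \eqref{eq:limit} is then positive, for instance, for $f(x)=x_1^2+\dots+x_d^2$ at every interior point of the diagonal; see Theorem \ref{thm:main}. Since $2/(3d)<1/(d+2)$ exactly when $d\ge5$, five is the dimension from which isotonic regression on a lattice can lose a power of $n$. No other choice of Bregman loss can repair this, as they all give the same fit.

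The exponent has a simple explanation. The layers on which $x_1+\dots+x_d$ is constant are antichains. An upper set whose boundary follows a layer can include the positive errors in it and exclude the negative ones. Stepping to the next layer forfeits some of these choices. Around a facet of radius $r$, in lattice units, the step costs about $r^{d-2}$. Ignoring the curvature of $f$ costs about $(r/N)^2r^{d-1}$. The two balance at $r=N^{2/3}$, where the bias is $N^{-2/3}$.

Sections \ref{sec:flows} and \ref{sec:general} use the flow that is dual to the regression problem, together with the monotonicity and test function methods of homogenization theory \citep{Minty,MT}. Section \ref{sec:rigid} proves that steps have a positive cost although they can adapt to the errors. This is a rigidity statement for an interface in a random field, of the kind proved for solid-on-solid models with weak disorder by \citet{BK}. In our problem there is no deterministic cost of a step, and the cost is created by the disorder itself. We use the coarse-graining idea of \citet{Chalker} and \citet{FFS}, and the device of transforming the disorder due to \citet{DZ}, which \citet{BGP} adapted to interfaces by shifting columns. On the finest scale we use graph containers \citep{KW,Sap} and a shift as in \citet{GK}. Containers were applied to antichains with random vertices by \citet{HK} and \citet{BKr}.

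Earlier theory for $\hat f$ with several covariates concerns consistency \citep{HPW} and global risk. \citet{CGS} for $d=2$ and \citet{HWCS} for all $d$ show that its worst-case mean squared error on the grid is minimax up to logarithms. The latter paper also shows that it adapts suboptimally to constant functions for $d\ge3$. \citet{DengZ} give risk bounds for block estimators, and \citet{Ren} derives pointwise limits on lattices in the additive model. We are not aware of an earlier pointwise limit theorem for the unrestricted estimator in \eqref{eq:model} with $d>1$, or of an earlier example of its suboptimality at a smooth, strictly increasing function.

\section{Flows and periodic problems}\label{sec:flows}

Throughout, $d\ge3$. The function $f$ is increasing on $[0,1]^d$ and twice continuously differentiable near an interior point $p$, and $a=\nabla f(p)\in(0,\infty)^d$. The errors are nondegenerate with mean zero, and each is a Lipschitz function of a standard normal variable. This includes normal and uniform errors. By Gaussian concentration, a function $\Psi$ of the errors with Euclidean Lipschitz constant one satisfies
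\begin{equation}\label{eq:conc}
\Prob(|\Psi-\E\Psi|>y)\le2e^{-cy^2},\qquad y>0.
\end{equation}
We extend the errors to an independent family on $\Lambda$. We write $|\cdot|$ for the maximum norm, and $c,C$ for positive constants that may change from line to line.

Let $x_N$ be a lattice point nearest to $Np$, and read $\hat f(p)$ as $\hat f(x_N/N)$. We move the origin to $x_N$ and put
\[
F(x)=N\{f((x_N+x)/N)-f(x_N/N)\},\quad \hat v(x)=N\{\hat f((x_N+x)/N)-f(x_N/N)\}.
\]
Let $S$ be the finite set of minimal nonzero elements of $\Lambda\cap[0,\infty)^d$. It generates both $\Lambda$ and its order. The \emph{edges} are the pairs $(x,x+s)$ with $s\in S$. For a function $\psi$ on sites and a function $J$ on edges, let
\[
\nabla_s\psi(x)=\psi(x+s)-\psi(x),\qquad \dv J(x)=\sum_{s\in S}\{J_s(x)-J_s(x-s)\},
\]
so that $\sum\psi\dv J=-\sum J\nabla\psi$.

\begin{definition}
A pair $(v,J)$ is a \emph{solution with signal $F$} on a set $O\subseteq\Lambda$ if
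\begin{equation}\label{eq:kkt}
\dv J=\eps+(F-v)/N\ \text{ on }O,\qquad J\ge0,\quad\nabla v\ge0,\quad J\nabla v=0,
\end{equation}
where the last three conditions hold on all edges that touch $O$. We call $J$ the \emph{flow}.
\end{definition}

These are the Kuhn--Tucker conditions of the least squares problem. Hence $\hat v$, with a suitable flow, is a solution away from the boundary of the design.

\begin{lemma}\label{lem:comp}
Let $(v,J)$ and $(v',J')$ be solutions on a finite set $O$ with signals $F\le F'$. If $v\le v'$ at all neighbors of $O$ outside $O$, then $v\le v'$ on $O$.
\end{lemma}
\begin{proof}
Let $X=\{x\in O:v(x)>v'(x)\}$. On an edge that leaves $X$ we have $\nabla v'>\nabla v\ge0$, so $J'=0$. On an edge that enters $X$ we have $\nabla v>0$, so $J=0$. Hence $\sum_X\dv(J-J')\ge0$. By \eqref{eq:kkt} every term of this sum is negative, so $X$ is empty.
\end{proof}

We will compare $\hat v$ with solutions on the torus $\Lambda/(4\iota N\Z^d)$, where $\iota$ is the index of $\Lambda$. The torus carries the errors of $[-2\iota N,2\iota N)^d$. Slopes $b$ are taken from an arbitrary fixed compact subset of $(0,\infty)^d$, on which constants may depend. Let $2\lambda_0$ be the minimum of $b\cdot s$ over these slopes and $s\in S$.

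\begin{definition}
Let $G$ be a deterministic function on the torus with $|\nabla_sG|\le\lambda$ for all $s$, where $0<\lambda\le\lambda_0$. Let $g$ be the Euclidean projection of $G+N\eps$ onto $\{g:\nabla_sg+b\cdot s\ge0\text{ for all }s\}$, and let $J$ be the Lagrange multiplier of least norm. We call $(v,J)$, with $v(x)=b\cdot x+g(x)$, the \emph{periodic solution} for $(b,G)$. It is \emph{stationary} if $G=0$.
\end{definition}

A periodic solution satisfies \eqref{eq:kkt} with signal $b\cdot x+G(x)$. We write $\bar g=\E g$, $\bar J=\E J$, $|\bar J|=\sum_s\bar J_s$, and
\[
w=N^{2/(d+2)},\qquad W=w\log N.
\]
Since $d\ge3$, the ratio $W^2/N$ decays like a power of $N$.

\begin{lemma}\label{lem:basic}
\begin{enumerate}[label=(\alph*)]
\item We have $|\nabla_s\bar g|\le\lambda$, and $\bar g=0$ in the stationary case.
\item Uniformly in $x$, $b$ and $G$, we have $g(x)-\bar g(x)=O_P(w)$. Moreover, $\|g-\bar g\|_\infty\le W$ outside an event of probability $O(N^{-c\log N})$.
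\item Each moment of $\|g-G\|_\infty$ and of $\|J\|_\infty$ is bounded by a power of $N$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) The proof of Lemma \ref{lem:comp}, applied on the torus, shows that $g$ is increasing in $G$. Adding a constant to $G$ adds it to $g$. The errors are invariant in law under translations, so $\bar g(\cdot+s)$ is the mean solution for $G(\cdot+s)$. This function lies between $G-\lambda$ and $G+\lambda$, which gives the bound. If $G=0$, then $\bar g$ is constant, and summing \eqref{eq:kkt} shows that it is zero.

(b) The value $v(x)$ is at most the average of $v$ over $x+[0,w]^d$. By (a), this average has mean at most $\E v(x)+Cw$. Projections are contractions, so it is a Lipschitz function of the errors with constant $CNw^{-d/2}=Cw$. The same reasoning with $x-[0,w]^d$ gives a lower bound. Now apply \eqref{eq:conc}.

(c) As $G$ is feasible, $\|g-G\|_2\le N\|\eps\|_2$. The increments $\nabla v$ have a positive sum around any directed cycle of the torus. Hence the support of $J$ contains no such cycle, and $\|J\|_\infty\le\sum|\dv J|$.
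\end{proof}

The next inequality is the source of all further estimates in this section. The errors cancel in it, because both flows have to carry them.

\begin{lemma}\label{lem:key}
Let $(v,J)$ and $(v',J')$ be periodic solutions with parameters $N$ and $N'\in[N/2,2N]$. Let $\beta$ be the larger of $\|\bar g-G\|_\infty$ and $\|\bar g'-G'\|_\infty$. Let $\psi$ and $\chi\ge0$ be deterministic. Assume either that $\chi$ is supported in $\{|x|\le N/4\}$, or that $N=N'$ and that $\chi$ and $\psi-\E v$ are functions on the torus. Then
\[
\sum\chi(\bar J-\bar J')\nabla\psi\le C(\|\psi-\E v\|_\infty+W)\Big\{\frac{\beta+W}{N}\sum\chi+\sum|\nabla\chi|(\bar J+\bar J')\Big\},
\]
where the supremum norm is taken over the support of $\chi$ and its neighbors.
\end{lemma}
\begin{proof}
On each edge, $(J-J')\nabla v=-J'\nabla v\le0$. With $\zeta=\psi-v$, summation by parts therefore gives
\begin{align*}
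\sum\chi(J-J')\nabla\psi&\le\sum\chi(J-J')\nabla\zeta\\
&=-\sum\chi\zeta\dv(J-J')-\sum_{x,s}\zeta(x+s)\nabla_s\chi(x)(J-J')_s(x).
\end{align*}
By \eqref{eq:kkt}, $\dv(J-J')=(G-g)/N-(G'-g')/N'$. Take expectations and use Lemma \ref{lem:basic} (b). The exceptional event is negligible by part (c) and the Cauchy--Schwarz inequality.
\end{proof}

For the stationary solution with slope $b$, the mean flow $\bar J_s$ does not depend on the site. We call $j_N(b)=\sum_s\bar J_s\,s\in[0,\infty)^d$ its \emph{flux}.

\begin{proposition}\label{prop:sigma}
The fluxes $j_N(b)$ are bounded, and the \emph{surface tension} $\sigma(b)=\lim_Nb\cdot j_N(b)$ exists. It is concave and positively homogeneous on $(0,\infty)^d$. For all slopes $b,b'$,
\begin{equation}\label{eq:sigma}
|b\cdot j_N(b)-\sigma(b)|\le CW^2/N,\qquad b\cdot j_N(b')\ge\sigma(b)-CW^2/N.
\end{equation}
\end{proposition}
\begin{proof}
Apply Lemma \ref{lem:key} to two stationary solutions, with $\psi(x)=b\cdot x$ and a cutoff $\chi$ on scale $N$. For $N'\in[N/2,2N]$ this gives
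\begin{equation}\label{eq:two}
b\cdot j_N(b)-b\cdot j_{N'}(b')\le C(W/N)\{W+|j_N(b)|+|j_{N'}(b')|\}.
\end{equation}
The number $\sigma_N=b\cdot j_N(b)$ is comparable to $|j_N(b)|$. For large $N$ we obtain $\sigma_N\le(1+CW/N)\sigma_{\lceil N/2\rceil}+CW^2/N$, so $\sigma_N$ is bounded. The right side of \eqref{eq:two} is therefore $O(W^2/N)$. Taking $b'=b$ and summing over dyadic scales proves convergence and the first bound in \eqref{eq:sigma}. Taking $N'=N$ proves the second.

A limit point $j$ of $j_N(b')$ satisfies $b\cdot j\ge\sigma(b)$ for all $b$, with equality at $b'$. Thus $\sigma$ is a minimum of linear functions.
\end{proof}

The surface tension depends only on $\Lambda$ and the law of the errors. Its superdifferential at $a$ is the nonempty compact convex set
\[
K=\{j\in\R^d: a\cdot j=\sigma(a),\ b\cdot j\ge\sigma(b)\text{ for all }b\in(0,\infty)^d\}.
\]

\begin{lemma}\label{lem:bias}
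For large $N$, every periodic solution satisfies $\|\bar g-G\|_\infty\le C\sqrt{\lambda N}$. The average of $|\bar J|$ over any ball of radius at least $CW$ is at most $C$.
\end{lemma}
\begin{proof}
Let $\beta=\|\bar g-G\|_\infty$ and $\chi(x)=\exp\{-\dist(x,x_1)/\rho\}$. Write $\langle\cdot\rangle$ for the average with weights $\chi$. Apply Lemma \ref{lem:key} with $\psi=\E v$ and with the stationary solution of the same slope as the second solution. We have $c\le\nabla\psi\le C$ and $|\nabla\chi|\le C\chi/\rho$, so
\[
\langle|\bar J|\rangle\le C+CW\big\{(\beta+W)/N+(\langle|\bar J|\rangle+1)/\rho\big\}.
\]
For $\rho\ge CW$ it follows that $\langle|\bar J|\rangle\le C(1+W\beta/N)$. Next, sum $\dv\bar J=(G-\bar g)/N$ against $\chi$. By Lemma \ref{lem:basic} (a),
\[
|G-\bar g|(x_1)\le C\lambda\rho+|\langle G-\bar g\rangle|\le C\lambda\rho+C(N+W\beta)/\rho.
\]
Choose $\rho=\sqrt{N/\lambda}$, for which $W/\rho\to0$, and maximize over $x_1$. This gives $\beta\le C\sqrt{\lambda N}$. Then $W\beta/N\le1$, and the second claim follows.
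\end{proof}

\section{Results for general lattices}\label{sec:general}

\subsection{Rates of convergence}

Periodic solutions serve as barriers for $\hat v$, and each use of them improves the bound on its error.

\begin{lemma}\label{lem:local}
There are constants $c_*,C_*$ such that, with $R_*=C_*(N^{2/3}+\sqrt{WN})$, the following holds with probability tending to one. For all powers of two $R\in[R_*,c_*N]$,
\begin{equation}\label{eq:local}
|\hat v-F|\le R^2/N\quad\text{on }\{|x|\le4R\}.
\end{equation}
Moreover, $\hat v(0)=O_P(\sqrt{R_*}+w)$.
\end{lemma}
\begin{proof}
The design has at most $(N+2)^{(N+1)^{d-1}}$ upper sets. By \eqref{eq:conc}, the sums of the errors over them are uniformly $o_P(N^d)$. Fix $\theta>0$, and choose $L=\{y\le x+\theta N(1,\dots,1)\}$ in \eqref{eq:minmax}. Each $U\cap L$ with $U\ni x$ is a difference of upper sets and contains a cube of side $\theta N$. Hence $\hat f(x/N)\le f(x/N+\theta(1,\dots,1))+o_P(1)$, uniformly near $p$. The lower bound is analogous. So $\hat f$ is uniformly consistent near $p$, which gives \eqref{eq:local} for the largest $R$.

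Assume \eqref{eq:local} for $R$, and fix $x$ with $|x|\le2R$. Let $b$ be the gradient of $F$ at $x$, and let $F_x(y)=F(x)+b\cdot(y-x)$. Then $|F(y)-F_x(y)|\le C|y-x|^2/N$ for $|y|\le 4R$. Consider the periodic solution for $b$ and
\[
G(y)=C_1(R/N)\min\{|y-x|,R\}.
\]
It has $\lambda\le CC_1R/N\le\lambda_0$ if $c_*$ is small. By Lemmas \ref{lem:basic} and \ref{lem:bias},
\[
\|g-G\|_\infty\le C\sqrt{C_1R}+W\le R^2/(4N),
\]
if $C_*$ is large in terms of $C_1$. With probability tending to one, this holds for all $x$ and $R$ at once.

For large $C_1$ we have $F\le F_x+G$ on $\{|y-x|\le R\}$. By \eqref{eq:local}, we also have $\hat v\le F_x+g$ at the outer neighbors of this set. Lemma \ref{lem:comp} gives $\hat v(x)-F(x)\le g(x)\le(R/2)^2/N$. Using $-G$ gives the lower bound, and hence \eqref{eq:local} for $R/2$.

For the smallest $R$ and $x=0$, the two barriers are $O(\sqrt{R_*})+O_P(w)$, by the same two lemmas. This proves the last claim.
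\end{proof}

\begin{theorem}\label{thm:rate}
The error $\hat f(p)-f(p)$ is $O_P(n^{-1/5})$ for $d=3$, it is $O_P(n^{-1/6}(\log n)^{1/4})$ for $d=4$, and it is $O_P(n^{-2/(3d)})$ for $d\ge5$.
\end{theorem}
\begin{proof}
The error is $\hat v(0)/N+O(1/N)$, and $\hat v(0)=O_P(w+(WN)^{1/4}+N^{1/3})$ by Lemma \ref{lem:local}. The three terms dominate for $d=3$, $d=4$ and $d\ge5$, respectively.
\end{proof}

\subsection{The limit in five or more dimensions}

From now on $d\ge5$. We put
\[
r=N^{2/3},\qquad\alpha=N^{1/3},\qquad q(y)=\tfrac12y^\top\nabla^2f(p)\,y.
\]
Then $W=o(\alpha)$, so both $W/r$ and $W^2/N$ are $o(1/\alpha)$.

\begin{definition}
A locally Lipschitz function $u$ on an open subset of $\R^d$ is a \emph{$K$-solution with datum $Q$} if there is a measurable $K$-valued field $j$ such that
\[
\dv j=Q-u\ \text{ in distributions},\qquad j\cdot\nabla u=\min_{j'\in K}j'\cdot\nabla u\ \text{ almost everywhere}.
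\]
\end{definition}

This is the Euler--Lagrange equation of $\int\{\tfrac12(u-Q)^2+\max_{j\in K}(-j\cdot\nabla u)\}$. If $K$ is a single point, then $u=Q$.

\begin{lemma}\label{lem:stab}
Let $u,u'$ be $K$-solutions on $\{|y|<T\}$, $T\ge1$, with data $Q\le Q'$ and Lipschitz constants at most $C_0T$. Then $u-u'\le CT^{-1/4}$ on $\{|y|\le T/4\}$, where $C$ depends only on $C_0$, $K$ and $d$.
\end{lemma}
\begin{proof}
Let $\zeta=(u-u')_+$ and $k=3d$. Let $\chi$ be a cutoff supported in $\{|y|<T\}$, with $\chi=1$ on $\{|y|\le T/2\}$ and $|\nabla\chi|\le C/T$. We have $u-u'\le-\dv(j-j')$ and $(j-j')\cdot\nabla(u-u')\le0$. Testing against $\chi^k\zeta^{k-1}$ gives
\[
\int(\chi\zeta)^k\le C\int(\chi\zeta)^{k-1}|\nabla\chi|.
\]
By H\"older's inequality, $\int(\chi\zeta)^k\le CT^{-2d}$. If $\zeta$ takes the value $h>0$ in $\{|y|\le T/4\}$, the Lipschitz bound yields $h^{3d}\min\{h/T,T\}^d\le CT^{-2d}$. Hence $h\le CT^{-1/4}$.
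\end{proof}

\begin{proposition}\label{prop:hom}
Let $Q$ be Lipschitz and constant outside a compact set. There is a unique Lipschitz $K$-solution $u$ on $\R^d$ with datum $Q$, and its Lipschitz constant is at most $C$ times that of $Q$. The periodic solution for the slope $a$ and $G(x)=\alpha Q(x/r)$ satisfies, for every $T$,
\[
\max_{|x|\le Tr}|g(x)/\alpha-u(x/r)|\to0\quad\text{in probability}.
\]
\end{proposition}
\begin{proof}
Uniqueness follows from Lemma \ref{lem:stab} with $T\to\infty$. By Lemma \ref{lem:basic} (b), it suffices to show that every subsequential limit of $\bar g(r\,\cdot)/\alpha$ is a $K$-solution.

These functions are uniformly bounded and uniformly Lipschitz, by Lemmas \ref{lem:bias} and \ref{lem:basic} (a). Along a subsequence they converge locally uniformly to a function $u$ with the stated Lipschitz bound. Let $\bar\jmath(x)=\sum_s\bar J_s(x)s$. For a smooth $\chi\ge0$ with compact support, write $[\phi]=\iota r^{-d}\sum_x\chi(x/r)\phi(x)$. By Lemma \ref{lem:bias}, we may assume that there is a bounded field $j$ with $[\bar\jmath]\to\int\chi j$ for all $\chi$. Since $r\alpha=N$, the equation $\dv\bar J=(G-\bar g)/N$ gives $\dv j=Q-u$.

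We use Lemma \ref{lem:key} with the cutoff $\chi(x/r)$ and with one stationary solution. The term in braces is then $O(r^{d-1})$. First let the stationary solution have slope $b$ and be the first of the two, with $\psi(x)=b\cdot x$. Together with \eqref{eq:sigma}, this gives
\begin{equation}\label{eq:h1}
[b\cdot\bar\jmath-\sigma(b)]\ge-o(1/\alpha).
\end{equation}
So, almost everywhere, $b\cdot j\ge\sigma(b)$ for all $b$.

For $\xi\in\mathbb Q^d$ let $j^\xi_N=j_N(a+\xi/\alpha)$. We may assume that $j_N^\xi\to j^\xi$ for all such $\xi$. Write $a=2(a+\xi/\alpha)-(a+2\xi/\alpha)$. By \eqref{eq:sigma} and the existence of directional derivatives of $\sigma$,
\begin{equation}\label{eq:h2}
a\cdot j_N^\xi\le2\sigma(a+\xi/\alpha)-\sigma(a+2\xi/\alpha)+o(1/\alpha)=\sigma(a)+o(1/\alpha).
\end{equation}
Hence $j^\xi\in K$. Also by \eqref{eq:sigma}, $\xi\cdot j_N^\xi\le\alpha\{\sigma(a+\xi/\alpha)-\sigma(a)\}+o(1)$, and the right side tends to $\min_{j'\in K}\xi\cdot j'$. So $j^\xi$ attains this minimum, and $K$ is the closed convex hull of the $j^\xi$.

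Now let the stationary solution have slope $a+\xi/\alpha$ and be the second of the two. Take $\psi(x)=a\cdot x+\alpha\tilde u(x/r)$, where $\tilde u$ is a mollification of $u$. Then
\begin{equation}\label{eq:h3}
\big[(\bar\jmath-j_N^\xi)\cdot\{a+\nabla\tilde u(\cdot/r)/\alpha\}\big]\le C_\chi\{\|\tilde u-u\|_\infty+o(1)\}/\alpha.
\end{equation}
In the limit this gives $a\cdot j\le\sigma(a)$, so $j\in K$ almost everywhere. By \eqref{eq:h1} with $b=a$ and by \eqref{eq:h2}, we have $[(\bar\jmath-j_N^\xi)\cdot a]\ge-o(1/\alpha)$. Subtract this from \eqref{eq:h3} and multiply by $\alpha$. We obtain
\[
\int\chi\,(j-j^\xi)\cdot\nabla\tilde u\le C_\chi\|\tilde u-u\|_\infty.
\]
Removing the mollification shows that $j\cdot\nabla u\le j^\xi\cdot\nabla u$ almost everywhere, for all $\xi$. Hence $j$ minimizes the inner product with $\nabla u$ over $K$.
\end{proof}

\begin{theorem}\label{thm:limit}
Let $d\ge5$. There are $K$-solutions on $\{|y|<T\}$ with datum $q$ and Lipschitz constants $O(T)$. As $T\to\infty$, all such families converge locally uniformly to the same function $u_q$. For every $T_0$,
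\[
\max_{|x|\le T_0r}\Big|N^{2/3}\Big\{\hat f\Big(\frac{x_N+x}N\Big)-f(p)-\frac{a\cdot x}{N}\Big\}-u_q\Big(\frac xr\Big)\Big|\to0\quad\text{in probability}.
\]
In particular, \eqref{eq:limit} holds.
\end{theorem}
\begin{proof}
Let $Q_T$ have compact support and Lipschitz constant $O(T)$, and agree with $q$ on $\{|y|\le3T\}$. Put
\[
Q_T^\pm(y)=Q_T(y)\pm\big(T^{-1}+C_2T^2\min\{1,(|y|/T-1)_+\}\big).
\]
Let $g^\pm$ and $u_T^\pm$ be the corresponding solutions from Proposition \ref{prop:hom}. On $\{|y|<T\}$, the functions $u_T^\pm\mp T^{-1}$ are $K$-solutions with datum $q$ and Lipschitz constants $O(T)$. By Lemma \ref{lem:stab}, any two such solutions with radii in $[T,2T]$ differ by $O(T^{-1/4})$ on $\{|y|\le T/4\}$. Summing over dyadic radii proves the first two claims.

By Taylor's theorem, $F(x)=a\cdot x+\alpha q(x/r)+o(\alpha)$ on $\{|x|\le3Tr\}$. There, $F$ lies between the two signals $a\cdot x+\alpha Q_T^\pm(x/r)$ for large $N$. Let $T$ be large. With probability tending to one, $|\hat v-F|\le CT^2\alpha$ on this set by Lemma \ref{lem:local}, and $|g^\pm-\alpha Q^\pm_T(\cdot/r)|\le C\sqrt{C_2T}\,\alpha$ by Lemmas \ref{lem:basic} and \ref{lem:bias}. If $C_2$ is large, it follows that $g^-\le\hat v-a\cdot x\le g^+$ at the outer neighbors of $\{|x|\le2Tr\}$. By Lemma \ref{lem:comp} the same holds inside. Let $N\to\infty$ and then $T\to\infty$.
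\end{proof}

For a Euclidean unit vector $\nu$, let $\omega(\nu)=\max_{j,j'\in K}\nu\cdot(j-j')$ be the width of $K$ in direction $\nu$.

\begin{proposition}\label{prop:explicit}
The value $u_q(0)$ depends only on the restriction of $q$ to $a^\perp$, and it is increasing in this restriction. If $q(y)=\tfrac12\mu(\nu\cdot y)^2$ on $a^\perp$, then
\[
u_q(0)=\operatorname{sign}(\mu)\Big(\frac{9|\mu|\,\omega(\nu)^2}{32}\Big)^{1/3}.
\]
\end{proposition}
\begin{proof}
The product $a\cdot j$ is constant on $K$. So adding a Lipschitz function of $a\cdot y$ to a $K$-solution and to its datum gives another $K$-solution. If two quadratic forms satisfy $q\le q'$ on $a^\perp$, then $q\le q'+CT|a\cdot y|$ on $\{|y|<T\}$. Lemma \ref{lem:stab} gives $u_q(0)\le u_{q'}(0)$.

We may therefore take $q(y)=\tfrac12\mu(\nu\cdot y)^2$ everywhere. Let $\mu>0$, and define $h$ by $\int_\R(h-\tfrac12\mu s^2)_+\,\mathrm ds=\omega(\nu)$. This is the stated value. We claim that $u=\max\{q,h\}$ is a $K$-solution. Outside the strip $\{q\le h\}$, let $j$ be a maximizer of $\nu\cdot j$ over $K$ where $\nu\cdot y<0$, and a minimizer where $\nu\cdot y>0$. Inside the strip, let $j$ move along the segment between these two points as a function of $s=\nu\cdot y$, with $\mathrm d(\nu\cdot j)/\mathrm ds=q-h$. This field has the required properties. The case $\mu<0$ is symmetric, and the case $\mu=0$ is trivial.
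\end{proof}

\section{Rigidity of optimal upper sets}\label{sec:rigid}

It remains to show that $K$ can have positive width. In this section $\Lambda=\Lambda_m$, and we are in one of two cases:
\begin{enumerate}[label=(\roman*)]
\item $m=1$ and $d$ is large;
\item $d\ge5$ is fixed and $m$ is large.
\end{enumerate}
The constants $c,C$ depend only on the law of the errors in case (i), and also on $d$ in case (ii). Primed constants may depend on $d$ and $m$ in both cases. We choose small constants $\delta,\theta,\kappa$ in this order, then $d$ or $m$, and finally let a side length $L$ tend to infinity.

\subsection{Height functions and contours}

Let $D=d-1$. We write a site $x$ as $(z,k)$, with \emph{column} $z=(x_1,\dots,x_D)$ and \emph{layer} $k=(x_1+\dots+x_d)/m$. This identifies $\Lambda_m$ with $\Z^D\times\Z$, and $S$ with $E\times\{1\}$, where
\[
E=\{e\in\Z^D: e\ge0,\ e_1+\dots+e_D\le m\},\qquad\Delta=\#E.
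\]
In both cases $\Delta$ is large. Two columns are adjacent if their difference lies in $E-E$. Distances between columns refer to this graph, and the distance between sites adds the difference of their layers. Let $B_\ell(z)$ be the ball of columns of radius $\ell$, and $V_\ell$ its size.

For a finitely supported $H\colon\Z^D\to\Z$, define
\[
\En(H)=\sum_{z,k}\eps(z,k)\big(\one\{k\ge H(z)\}-\one\{k\ge0\}\big).
\]
The set $\{k\ge H(z)\}$ is an upper set if and only if $H(z+e)\le H(z)+1$ for all $z$ and all $e\in E$. Let $\Hc_L$ be the finite class of such \emph{height functions} with support in $[-L,L]^D$, and let $M(L)=\max_{\Hc_L}\En$.

For a finitely supported $\tau\colon\Z^D\to\Z$, put
\[
\gamma(z)=\min_{e\in E}\tau(z-e),\qquad t(\tau)=\sum_z\{\tau(z)-\gamma(z)\}.
\]
The number $t=t(\tau)$ measures the total size of the steps of $\tau$. For each $e\in E$, the differences $\tau(z)-\gamma(z+e)$ are nonnegative and sum to $t$. It follows that
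\begin{equation}\label{eq:shift}
\|\tau-\tau(\cdot+h)\|_1\le2\ell t\quad\text{for }h\in B_\ell(0).
\end{equation}
We call $\tau$ \emph{closed} if $\tau(z)=\max_e\gamma(z+e)$ for all $z$. For a height function $H$, the function $\tau(z)=\max_eH(z+e)$ satisfies
\begin{equation}\label{eq:sandwich}
\tau-1\le H\le\gamma\le\tau,
\end{equation}
and is therefore closed. A column $z$ is \emph{rough} if $\tau$ is not constant on $B_1(z)$. A site $(z,k)$ is \emph{rough} if $\one\{\tau\le k\}$ is not constant on $B_1(z)$.

We also need the $\Delta$-regular bipartite graph with vertices $(z,k,\pm)$, in which $(z,k,+)$ is joined to $(z+e,k,-)$ for $e\in E$. For integer functions $\phi,\phi'$, let
\[
I(\phi,\phi')=\{(z,k,+):k\ge\phi(z)\}\cup\{(z,k,-):k<\phi'(z)\}.
\]
If $\tau$ is closed, then $I(\tau,\gamma)$ is a maximal independent set. An edge with both ends outside this set is called \emph{open}. The open edges are those with $\gamma(z+e)\le k<\tau(z)$. There are exactly $\Delta t$ of them, and the site $(z,k)$ of each is rough.

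\begin{lemma}\label{lem:net}
Let $\tau$ be closed. A set of rough sites in which any two of the same layer are at distance at least $5$ has at most $Ct/\Delta$ elements. In particular, $\|\tau\|_\infty\le Ct/\Delta$.
\end{lemma}
\begin{proof}
For a rough site $(z,k)$ there are adjacent columns $z_0,z_1$, one of them $z$, with $\tau(z_0)\le k<\tau(z_1)$. Choose $z_2\in z_1+E$ with $\gamma(z_2)=\tau(z_1)$. Then
\begin{equation}\label{eq:ends}
\gamma(z_0+e)\le k<\tau(z_2-e')\quad\text{for all }e,e'\in E.
\end{equation}

In case (ii), put $y=z_0+e\in B_2(z)$ and $h=y-z_2+e'\in B_3(0)$. Each site of the set yields $\Delta^2$ triples $(h,y,k)$ with $\gamma(y)\le k<\tau(y-h)$, and all these triples are distinct. By \eqref{eq:shift} there are at most $7tV_3$ such triples. As $V_3\le(6m+1)^D\le C\Delta$, the claim follows.

In case (i), choose $z_3\in(z_0+E)\cap(z_1+E)$. For $e\ne e'$ put $h=e-e'$, and consider the following path in layer $k$:
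\[
(z_0+e,-),\ (z_0+h,+),\ (z_3+h,-),\ (z_1+h,+),\ (z_2+h,-),\ (z_2-e',+).
\]
Mark the $+$ vertices with $\tau\le k$ and the $-$ vertices with $\gamma\le k$. By \eqref{eq:ends} the path starts marked and ends unmarked. An edge with exactly one marked end is open, so the path contains an open edge. For $m=1$ the differences $e-e'$ with $e\ne e'$ are distinct, so each edge lies on at most four of the paths. Thus at least $\Delta(\Delta-1)/4$ open edges of layer $k$ have their $+$ end in $B_2(z)$. There are $\Delta t$ open edges in total, and the claim follows.

For the last statement, choose one rough site in each layer $k$ with $\min\tau\le k<\max\tau$.
\end{proof}

Small steps can be profitable, so only the large ones should be charged. The next lemma separates them.

\begin{lemma}\label{lem:contour}
Let $H\in\Hc_L$ and $\tau=\max_eH(\cdot+e)$. Either $\|H\|_\infty\le(\log L)^{C'}$, or there is a closed function $\tilde\tau$, with set of rough columns $\Gamma$ and $t=t(\tilde\tau)$, that has the following properties.
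\begin{enumerate}[label=(\alph*)]
\item The set $\Gamma$ and the support of $\tilde\tau$ lie in $[-L-2m,L+2m]^D$, and $\|H-\tilde\tau\|_\infty\le(\log L)^{C'}$.
\item We have $\tau=\tilde\tau$ within distance $5$ of $\Gamma$, and $|\tau-\tilde\tau|\le\dist(\cdot,\Gamma)$ everywhere.
\item There is a set $\Nc$ of at most $Ct/\Delta$ sites such that every rough site of $\tilde\tau$ is within distance $5$ of $\Nc$. It is a union of $\varrho$ sets, each connected by steps of length at most $C$, where $1\le\varrho\le C't(\log L)^{-20}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Split the rough columns of $\tau$ into components $\Gamma_i$ under steps of length at most $5$. If $\tau$ changes between two adjacent columns, both lie in one component. Every cycle of the column graph is a sum of cycles of diameter at most two. Indeed, a step $e-e'$ can be replaced by unit steps within a ball of radius one, and cycles of unit steps are sums of unit squares. On such a short cycle all changes of $\tau$ belong to one component. The increments of $\tau$ within $\Gamma_i$, extended by zero, are therefore the increments of a function $\tau_i$. We normalize it to vanish outside the smallest box containing $\Gamma_i$.

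Then $\tau=\sum\tau_i$, and on each ball of radius one at most one $\tau_i$ is not constant. So every partial sum is closed, its rough columns form the corresponding union of components, and $t$ is additive. Each $\tau_i$ is constant along every path that avoids $\Gamma_i$, and hence on every other component. Also, $t(\tau_i)\le\#\Gamma_i\le C't(\tau_i)$ by \eqref{eq:sandwich} and \eqref{eq:shift}.

Call a component large if its diameter in the maximum norm is at least $(\log L)^{20}$. A large component has $t(\tau_i)\ge c'(\log L)^{20}$. If $\Gamma_i$ is not large and $\tau_i(z)\ne0$, then $\Gamma_i$ lies in the cube of radius $(\log L)^{20}$ around $z$. By Lemma \ref{lem:net}, the sum of $|\tau_i(z)|$ over these components is at most $(\log L)^{C'}$. If no component is large, we are in the first alternative.

Otherwise, select all large components. At each stage let $\Gamma$ be the union of the selected components, and $\tilde\tau$ the sum of their $\tau_i$. Every unselected $\tau_i$ vanishes on $\Gamma$, since no large component fits in its box. While there is a column $z$ with $|\tau-\tilde\tau|(z)>\dist(z,\Gamma)$, take a shortest path from $z$ to $\Gamma$ and select all components that meet it. Each $\tau_i$ that remains unselected vanishes on the path, and hence on the enlarged $\Gamma$. The length of the path is therefore less than $\sum\|\tau_i\|_\infty\le C\sum t(\tau_i)/\Delta$, with sums over the newly selected components. When the process stops, (a) and (b) hold, and the paths have total length at most $Ct/\Delta$.

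Let $\Sigma$ consist of the rough sites of $\tilde\tau$ and the sites $(z,\tilde\tau(z))$ with $z$ on one of the paths. The rough sites in a column $z\in\Gamma$ form an interval that contains the layer $\tilde\tau(z)$ or $\tilde\tau(z)-1$. If $\tilde\tau$ changes between adjacent columns, their intervals share a layer. So under steps of length at most $7$, the set $\Sigma$ has no more components than there are large $\Gamma_i$. A maximal $5$-separated subset $\Nc$ of $\Sigma$ satisfies (c), by Lemma \ref{lem:net}.
\end{proof}

\subsection{Coarse approximations}

We fix one outcome of this construction for each $H\in\Hc_L$ in the second alternative. It does not involve the errors, and neither does the next one. By Lemma \ref{lem:contour} (c),
\begin{equation}\label{eq:tlarge}
t\ge c'(\log L)^{20}.
\end{equation}
All sites that we will have to specify lie in a fixed box with at most $L^{C'}$ points.

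\begin{lemma}\label{lem:coarse}
To each $\tilde\tau$ one can assign integer functions $\phi_\ell$, $\ell=4,8,16,\dots$, with the following properties.
\begin{enumerate}[label=(\alph*)]
\item We have $\|\phi_\ell-\tilde\tau\|_1\le8\ell t$, and $\phi_\ell(z)$ lies between the minimum and the maximum of $\tilde\tau$ on $B_\ell(z)$. For $\ell>Ct^{1/3}$ we have $\phi_\ell=0$.
\item For given $t$ and $\ell$, at most $\exp(\kappa t\ell^{-5/2})$ sequences $(\phi_\ell,\phi_{2\ell},\dots)$ occur.
\end{enumerate}
\end{lemma}
\begin{proof}
We first note that
\begin{equation}\label{eq:vol}
V_\ell\ge\binom{\ell m+D}{D}\ge c(\ell mD)^4,\qquad\ell\ge4.
\end{equation}
Indeed, let $y=\max\{\ell m,D\}$, and recall that both $\ell m$ and $D$ are at least $4$. The binomial coefficient is always at least $y^4/4!$, and it is at least $y^8/8!$ if both numbers are at least $8$.

Let $A=\{(z,k):k\ge\tilde\tau(z)\}$. The \emph{disc} around a site $(z,k)$ is $B_\ell(z)\times\{k\}$, and $P_\ell$ denotes averaging over discs. We construct sets $A_\ell$ such that $\#(A_\ell\triangle A)\le8\ell t$, and such that $\one_A$ is not constant on the disc around any site of $A_\ell\triangle A$. For all large $\ell$ we can take $A_\ell=\{k\ge0\}$.

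Given $A_{2\ell}$, start from $\psi=\one_{A_{2\ell}}$. While there is a site $x$ with $|P_\ell(\one_A-\psi)(x)|\ge1/4$, add $\pm1/4$ to $\psi$ on the disc around $x$, with the sign of this average. We call $x$ a \emph{center}. Each step lowers $\|\one_A-\psi\|_2^2$ by at least $V_\ell/16$. The number of steps is therefore at most
\[
k_\ell=256\,\ell t/V_\ell\le Ct\ell^{-3}.
\]
At the end put $A_\ell=\{P_\ell\psi>1/2\}$. On $A_\ell\triangle A$ we have $|P_\ell\one_A-\one_A|>1/4$, while $\|P_\ell\one_A-\one_A\|_1\le2\ell t$ by \eqref{eq:shift}. So $A_\ell$ has both required properties. For $\ell>Ct^{1/3}$ no step is taken on this or any larger scale, so $A_\ell=\{k\ge0\}$. The functions $\phi_\ell(z)=\sum_k(\one\{k\ge0\}-\one_{A_\ell}(z,k))$ satisfy (a).

Given $A_{2\ell}$, the set $A_\ell$ is determined by the multiset of signed centers. Suppose that there are $k$ of them, $1\le k\le k_\ell$. Each is within distance $C\ell$ of $\Nc$ or of an earlier center. So $\Nc$ and the centers are spanned by at most $\varrho$ trees of total length at most $C(t+\ell k)$. List the centers by traversing these trees. Specify the first center in each tree directly, and every other by its displacement from its predecessor.

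The lengths of the displacements sum to at most $C(t+\ell k)$, and there are at most $(3m(l+1))^d$ displacements of length $l$. By the inequality of arithmetic and geometric means, the logarithm of the number of choices is at most
\[
Cdk_\ell\log\{Cm(\ell+t/k_\ell)\}+C'\min\{k_\ell,\varrho\}\log L.
\]
By \eqref{eq:vol}, the first term is at most $Cd\ell tV_\ell^{-7/8}\le C(md)^{-5/2}t\ell^{-5/2}$. The second is at most $C't\ell^{-5/2}/\log L$. To see this, use the bound on $\varrho$ if $\ell\le(\log L)^4$, and the bound on $k_\ell$ otherwise. Summing over the scales $\ell,2\ell,\dots$ proves (b).
\end{proof}

\subsection{The cost of a step}

We now remove the steps of $\tilde\tau$ from $H$. Let $Z$ be the set of columns within distance $4$ of $\Gamma$. Outside $Z$ put $H'=H-\tilde\tau$. For $z\in Z$ choose $H'(z)\in\{-1,0\}$ so as to maximize $\En(H'+\phi_4)$.

By \eqref{eq:sandwich} and Lemma \ref{lem:contour} (b), $H'$ takes values in $\{-1,0\}$ within distance $5$ of $\Gamma$. So it satisfies the constraint on height functions for adjacent columns of which one is in $Z$. For all other adjacent columns it has the same increments as $H$. Therefore
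\begin{equation}\label{eq:flat}
H'\in\Hc_{L+6m},\qquad|H'|\le1+\dist(\cdot,\Gamma).
\end{equation}

\begin{lemma}\label{lem:gain}
There is $c_0>0$, not depending on $\kappa$, such that with probability $1-O(L^{-2})$, we have $\En(H)\le\En(H'+\phi_4)-c_0t$ for all $H$.
\end{lemma}
\begin{proof}
Give the vertex $(z,k,+)$ the weight $\eps(z,k-1)_+$, and the vertex $(z,k,-)$ the weight $\eps(z,k)_-$. All weights have the same mean $\mu_1>0$. For vertex sets with finite symmetric difference, $\wt(X)-\wt(X')$ denotes the weight of $X\setminus X'$ minus that of $X'\setminus X$.

Column by column, $\En(H)$ is the weight of $I(H+1,H)$ minus that of $I(1,0)$. By \eqref{eq:sandwich}, $I(H+1,H)\subseteq I(\tau,\gamma)$. In each column, the weight of $I(\phi_4,\phi_4)$ is the one obtained from the better of the heights $\phi_4-1$ and $\phi_4$. Let $\tilde\gamma=\min_e\tilde\tau(\cdot-e)$. On $Z$ we have $(\tau,\gamma)=(\tilde\tau,\tilde\gamma)$, and outside $Z$ we have $\tilde\tau=\tilde\gamma=\phi_4$ and $H=H'+\phi_4$. Hence
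\[
\En(H)-\En(H'+\phi_4)\le\wt(I)-\wt(I_0),\qquad I=I(\tilde\tau,\tilde\gamma),\quad I_0=I(\phi_4,\phi_4).
\]
Here $\#(I\triangle I_0)\le65t$ and $\#(I\setminus I_0)-\#(I_0\setminus I)=-t$. The mean of the right side is thus $-\mu_1t$, but there are too many sets $I$ for a direct union bound.

\emph{A container for $I$.} Start with $P=I_0$. While some vertex of $I$ has at least $\theta\Delta$ neighbors in $P$, record it and delete its neighbors from $P$. Only vertices outside $I$ are deleted, so at most $65t/(\theta\Delta)$ vertices are recorded. Let $X\supseteq I$ be the set of vertices with fewer than $\theta\Delta$ neighbors in $P$. A vertex of $X\setminus I$ has at least $\Delta/2$ edges that are open or end in $I\setminus I_0$. So $\#(X\setminus I)\le134t$.

Next, while some vertex of $I$ has at least $\theta\Delta$ neighbors in $X$, record it and delete its neighbors from $X$. This takes at most $134t/(\theta\Delta)$ steps. Finally, delete at once all vertices that still have at least $\theta\Delta$ neighbors in $X$. We still have $I\subseteq X$. Every vertex of $X\setminus I$ now has at least $(1-\theta)\Delta$ edges that leave $X$. These edges are open and distinct, so
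\[
\#(X\setminus I)\le t/(1-\theta)\le(1+2\theta)t.
\]

\emph{The number of containers.} The set $X$ is determined by $I_0$ and the two recorded sets. By Lemma \ref{lem:coarse} (a), each vertex of $I\triangle I_0$ is within distance $4$ of a rough site. So all recorded vertices are within distance $C$ of $\Nc$. Balls of radius $C$ have at most $\Delta^C$ points. Counting spanning trees, there are at most $\exp\{C(t/\Delta)\log\Delta+C'\varrho\log L\}$ possibilities for $\Nc$. Given $\Nc$, there are at most $\exp\{C\theta^{-1}(t/\Delta)\log\Delta\}$ possibilities for the recorded sets. For large $\Delta$ and $L$, Lemma \ref{lem:coarse} (b) shows that at most $e^{2\kappa t}$ pairs $(I_0,X)$ occur.

\emph{Two cases.} For each such $X$ fix a maximal matching $\Mc$ of the graph induced on $X$. Each of its edges has an end in $X\setminus I$, so $\#\Mc\le2t$. The random variables below have Lipschitz constant at most $C\sqrt t$ in the errors. We bound them by \eqref{eq:conc} and a union bound, with failure probability at most $Ce^{-\kappa t}$.

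Suppose that $\#\Mc\ge\delta t$. The weight of $X\setminus I$ is at least the sum, over the edges of $\Mc$, of the smaller of the two end weights. These two weights are independent, so their minimum has a mean $\mu_2>0$. The mean of $\wt(X)-\wt(I_0)$ is at most $2\theta\mu_1t$. A union bound over $(I_0,X)$ gives
\[
\wt(I)-\wt(I_0)\le(2\theta\mu_1-\delta\mu_2+C\sqrt\kappa)\,t.
\]

Suppose that $\#\Mc<\delta t$. The unmatched vertices of $X$ are pairwise nonadjacent, and $I$ is a maximal independent set. So an unmatched vertex belongs to $I$ exactly if it has no matched neighbor in $I$. There are therefore at most $3^{\delta t}$ possibilities for $I$. A union bound over $(I_0,I)$ gives
\[
\wt(I)-\wt(I_0)\le(-\mu_1+C\sqrt{\delta+\kappa})\,t.
\]
By the order in which $\delta,\theta,\kappa$ are chosen, both bounds are at most $-c_0t$. By \eqref{eq:tlarge}, the failure probabilities sum over $t$ to $O(L^{-2})$.
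\end{proof}

The function $H'+\phi_4$ need not be a height function. But it evaluates the height function $H'$ on shifted errors, and shifting does not change their law.

\begin{lemma}\label{lem:chain}
With probability $1-O(L^{-2})$, we have $\En(H'+\phi_4)\le M(L+6m)+C\sqrt\kappa\,t$ for all $H$.
\end{lemma}
\begin{proof}
Fix $t$, $\ell$ and a sequence $(\phi_\ell,\phi_{2\ell},\dots)$ that occurs. Let $\mathcal C_\ell$ be the class of $H''\in\Hc_{L+6m}$ such that
\[
|H''|\le2l+1\ \text{ on }\{\phi_l\ne\phi_{2l}\},\qquad l=\ell,2\ell,\dots,
\]
and put $\Phi_\ell(\phi)=\max_{H''\in\mathcal C_\ell}\En(H''+\phi)$. Then $\Phi_\ell(\phi)=\En(\phi)+\Psi(\eps^\phi)$. Here $\Psi$ is the maximum of $\En$ over $\mathcal C_\ell$ as a function of the errors, and $\eps^\phi(z,k)=\eps(z,k+\phi(z))$.

We have $\|\phi_\ell-\phi_{2\ell}\|_1\le24\ell t$. Condition on the errors in the columns where $\phi_\ell=\phi_{2\ell}$. Then $\Psi(\eps^{\phi_\ell})$ and $\Psi(\eps^{\phi_{2\ell}})$ have the same conditional law. By the definition of $\mathcal C_\ell$, both are Lipschitz in the remaining errors with constant $\{24\ell t(2\ell+1)\}^{1/2}$. Also, $\En(\phi_\ell)-\En(\phi_{2\ell})$ is a signed sum of at most $24\ell t$ errors. So \eqref{eq:conc} gives
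\[
\Prob\{\Phi_\ell(\phi_\ell)-\Phi_\ell(\phi_{2\ell})>y\}\le6\exp\{-cy^2/(\ell^2t)\}.
\]
Take $y=y_\ell=C\sqrt\kappa\,t\ell^{-1/4}$. By Lemma \ref{lem:coarse} (b), the probability that this event occurs for some sequence is at most $6\exp(-\kappa t\ell^{-5/2})$. Only scales $\ell\le Ct^{1/3}$ matter, and for these $t\ell^{-5/2}\ge ct^{1/6}$. By \eqref{eq:tlarge}, the sum over $\ell$ and $t$ is $O(L^{-2})$.

The set $\{\phi_l\ne\phi_{2l}\}$ lies within distance $2l$ of $\Gamma$, so $H'\in\mathcal C_4$ by \eqref{eq:flat}. Moreover, $\mathcal C_\ell\subseteq\mathcal C_{2\ell}$. Outside the exceptional event we therefore have $\En(H'+\phi_4)\le\Phi_4(\phi_4)$ and $\Phi_\ell(\phi_\ell)\le\Phi_{2\ell}(\phi_{2\ell})+y_\ell$ for all $\ell$. For large $\ell$, $\Phi_\ell(\phi_\ell)=M(L+6m)$. Summing the $y_\ell$ completes the proof.
\end{proof}

\begin{proposition}\label{prop:rigid}
In cases (i) and (ii), with probability $1-O(L^{-2})$, all $H\in\Hc_L$ satisfy
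\[
\En(H)\le M(L+6m)-c\|H\|_1/L+L^{D-1}(\log L)^{C'}.
\]
\end{proposition}
\begin{proof}
In the first alternative of Lemma \ref{lem:contour} this is immediate. In the second, Lemmas \ref{lem:gain} and \ref{lem:chain} give $\En(H)\le M(L+6m)-c_0t/2$ for small $\kappa$. Summing \eqref{eq:shift} along a coordinate direction gives $\|\tilde\tau\|_1\le5Lt$ for large $L$. Now use Lemma \ref{lem:contour} (a).
\end{proof}

\section{Failure of pointwise optimality}\label{sec:failure}

By Proposition \ref{prop:rigid}, an upper set cannot follow a gently curved surface without a loss. This forces a corner in the surface tension. In this section $d$ and $m$ are fixed, and all constants may depend on them.

\begin{proposition}\label{prop:corner}
In cases (i) and (ii), the superdifferential $K$ of $\sigma$ at $a=(1,\dots,1)$ has positive width in every direction orthogonal to $a$.
\end{proposition}
\begin{proof}
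The function $\sigma$ is invariant under permutations of the coordinates, and these act irreducibly on $a^\perp$. So $K-K$ spans either $a^\perp$ or $\{0\}$. Suppose that $K$ is a single point. All statements below hold with probability tending to one as $N\to\infty$.

We first bound $M$. For the stationary solution with slope $a$ we have $\eps=\dv J+g/N$. Let $H\in\Hc_{\lfloor5r\rfloor}$, and sum by parts in the definition of $\En(H)$. As $J\ge0$, the divergence term contributes at most the total flow from layer $-1$ to layer $0$ over the columns $|z|\le6r$. This flow has mean $O(r^D)$. Since $\|H\|_\infty\le Cr$, the other term contributes at most $CWr^{D+1}/N=o(r^D)$. Hence $M(\lfloor5r\rfloor)\le r^D\log r$.

The function $M$ is nonnegative and increasing. So there is an integer $L\in[3r,4r]$ with $M(L+6m)-M(L)\le Cr^{D-1}\log r$. Proposition \ref{prop:rigid} holds for all $L$ in this range at once, and gives
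\begin{equation}\label{eq:rigid}
\En(H)-M(L)\le-c\|H\|_1/r+r^{D-1}(\log r)^C,\qquad H\in\Hc_L.
\end{equation}
Let $H_0$ attain $M(L)$.

Now let $(v,J)$ be the periodic solution for the slope $a$ and $G=\alpha Q(\cdot/r)$, where $Q(y)=(2-|y|)_+-1$. As $K$ is a point, Proposition \ref{prop:hom} gives $g=G+o(\alpha)$ on $\{|x|\le Cr\}$, for any fixed $C$. Over the columns $|z|\le5r$, let $H_1$ be the height of the upper set $\{v\ge0\}$. Then $H_1>0$ for $|z|\ge2r$, and $H_1\le-\alpha/(3m)$ for $|z|\le r/(4d)$. So $H=\min\{H_0,H_1\}$, extended by zero, belongs to $\Hc_L$, and
\begin{equation}\label{eq:cap}
\|H\|_1\ge c\alpha r^D.
\end{equation}

Let $X=\{(z,k):H(z)\le k<H_0(z)\}$. No flow enters $X$. Indeed, if an edge ending in $X$ carries flow, then $v$ is constant on it, so $v\ge0$ at its starting point. That point also lies outside the upper set of $H_0$, and hence in $X$. By \eqref{eq:kkt},
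\[
\En(H)-M(L)=\sum_X\eps\ge-\sum_X\frac{|G-g|}N\ge-o(1/r)\,(\|H\|_1+\|H_0\|_1).
\]
Add the inequalities \eqref{eq:rigid} for $H$ and for $H_0$. We obtain $\|H\|_1+\|H_0\|_1\le r^D(\log r)^C$, which contradicts \eqref{eq:cap}.
\end{proof}

\begin{theorem}\label{thm:main}
For each law of the errors as in Section \ref{sec:flows}, there are integers $d_0$ and $m_0(d)$ with the following property. Let either $\Lambda=\Z^d$ and $d\ge d_0$, or $\Lambda=\Lambda_m$ with $d\ge5$ and $m\ge m_0(d)$. Suppose that $\nabla f(p)$ is a positive multiple of $(1,\dots,1)$, and that the restriction of $\nabla^2f(p)$ to $\nabla f(p)^\perp$ is semidefinite and nonzero. Then
\[
n^{2/(3d)}\{\hat f(p)-f(p)\}
\]
converges in probability to a nonzero constant, with the sign of this restriction. In particular, $n^{1/(d+2)}|\hat f(p)-f(p)|\to\infty$ in probability.
\end{theorem}
\begin{proof}
As $\sigma$ is homogeneous, $K$ is the set in Proposition \ref{prop:corner}. In the positive semidefinite case, $q(y)\ge\tfrac12\mu(\nu\cdot y)^2$ on $a^\perp$ for some $\mu>0$ and some unit vector $\nu\perp a$. Since $\omega(\nu)>0$, Proposition \ref{prop:explicit} gives $u_q(0)>0$. The negative case is symmetric. The claim follows from Theorem \ref{thm:limit}, because $n/N^d\to1/\iota$.
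\end{proof}

For example, the theorem applies to $f(x)=x_1^2+\dots+x_d^2$ with normal errors, at every interior point of the diagonal. The example is stable. By the inverse function theorem, any increasing function close to this one in $C^2$ has a curve of points with diagonal gradient and positive definite Hessian. On the designs of Theorem \ref{thm:main}, the maximal error of $\hat f$ near the center of the cube is thus at least of order $n^{-2/(3d)}$ for all these functions. On the ordinary grid, the block estimator has error $O_P(n^{-1/(d+2)})$ at the same points \citep{HZ}.

Two questions are not settled here. The proof does not give a useful value of $d_0$. For the ordinary grid with $5\le d<d_0$, Theorem \ref{thm:limit} holds, and the conclusion of Theorem \ref{thm:main} is equivalent to $\sigma$ having a corner at $(1,\dots,1)$, which we have not proved. Furthermore, $\sigma$ is differentiable at almost every gradient. For these gradients Theorem \ref{thm:limit} shows that the error is $o_P(n^{-2/(3d)})$, but it does not identify the exact order.

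\end{document}
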